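# Identification of Nonlinear Panel Models with Fixed Effects and Feedback, with an Application to Transformation and Censored Regression Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a large class of nonlinear fixed-effects models is point identified from two periods when past outcomes feed back into the regressors. The outcome is an unknown function of the regressors and of a scalar unobservable, and is monotone in the unobservable. The error distribution is unknown, the feedback process is not modelled, and no completeness condition is imposed. We require instead that the regressors be recurrent. For stationary data, our condition is necessary and sufficient. We then specialize to transformation models. There we allow for censoring and time effects, bound the identified set when outcomes are discrete, and construct a $\sqrt n$-consistent estimator of the slope.

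## 1 Introduction

We establish point identification in nonlinear panel models whose regressors are predetermined rather than strictly exogenous. Arellano and Honoré (2001, p. 3265) named strict exogeneity as the main limitation of the nonlinear panel literature, and Bonhomme, Dano and Graham (2025) find that this remains largely true. Outside additive and multiplicative models, the identification results that we know of use a parametric outcome equation, a special regressor, or a completeness condition. We show that none of these is needed when the outcome is continuous or censored.

The model is
$$Y_{it}=H(X_{it},\,\alpha_i-U_{it}),\qquad i=1,\dots,n,\quad t=1,\dots,T, \tag{1.1}$$
where $H$ is unknown and non-decreasing in its last argument, $\alpha_i$ is a fixed effect, and $U_{it}$ is an error term. A leading case is the transformation model
$$Y_{it}=h\big(\alpha_i+m(X_{it})-U_{it}\big), \tag{1.2}$$
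which includes censored regression and multiple-spell duration models.

Four features define the problem:

1. the regressors are **predetermined**, so they may respond to past outcomes and to $\alpha_i$, and may include lagged outcomes;
2. $H$ and the error distribution are **nonparametric**;
3. no **completeness** condition is imposed;
4. the panel is short, with $T=2$ enough.

Some restriction on the regressors is unavoidable, because even the linear model can be unidentified when they follow a random walk. We assume that they are recurrent, in one of two non-nested senses. If they take finitely many values, it suffices that one value can be reached from all others in the observed transition matrix.

We make three contributions. First, we identify $H$ when it is strictly increasing, and with it every unit's counterfactual outcomes. For stationary data we give a necessary and sufficient condition, and allow an arbitrary time-varying increasing transformation of the outcome. Second, we identify $h$ and $m$ in (1.2) with censoring at an unknown point and with time effects. For discrete outcomes, we show that the identified set of the slope shrinks to a point as the categories become fine. Third, we estimate the slope at the parametric rate.

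Our starting point is the *time-varying binarization* of Botosaru, Muris and Pendakur (2020). They cut the outcome at a different threshold in each period, compare the resulting binary variables given the whole regressor path, and reassemble the transformation from these comparisons. With feedback, one cannot condition on future regressors. We therefore let the threshold move with the regressor:
$$D_t=1\{Y_t\ge q(X_t)\}.$$
We call the rule $q$ *balanced* if $E[D_2-D_1\mid X_1]=0$. This property can be checked in the data. Our main step shows that the balanced rules are exactly those that set the same hurdle for $\alpha-U_t$ at every value of the regressor. Varying the hurdle then traces out $H$.

Section 2 discusses earlier work. Section 3 treats the general model, Section 4 treats transformation models, and Section 5 treats estimation. The Appendix contains the proofs.

## 2 Existing Literature

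We organize the comparison around the four features. Bonhomme (2025) gives a broader survey of feedback.

**Feature 1: The regressors are predetermined.** Manski (1987) and Botosaru, Muris and Pendakur (2020) assume strict exogeneity. So does Ishihara (2020), who studies nonseparable models with a scalar unobservable.

Under feedback, many results are negative or deliver bounds. Chamberlain (2022) shows that average random coefficients are not identified, and Bonhomme, Dano and Graham (2023) show that point identification fails in the binary logit model. Chernozhukov et al. (2013) bound average and quantile effects under a predetermined form of time homogeneity. Gao and Wang (2024), Chesher, Rosen and Zhang (2026) and Botosaru, Loh and Muris (2026) characterize identified sets. We show that the bounds collapse when the unobservable is scalar, the outcome is continuous, and the regressors are recurrent.

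**Feature 2: The outcome equation is nonparametric.** Bonhomme, Dano and Graham (2025) characterize all feedback-robust moment conditions for a parametric outcome density. They establish point identification in the mixed proportional hazards model with a Weibull baseline hazard. We leave the baseline hazard, the index and the error distribution unspecified, at the cost of the recurrence condition.

Honoré (1993) and Honoré and Hu (2004) study the Tobit model with lagged or predetermined regressors. The device of cutting the outcome at a regressor-dependent point appears there, for a known transformation and a linear index. Su and Lu (2013) study the additive nonparametric model through a linear integral equation of the second kind. Our balance condition is a nonlinear counterpart of that equation. Honoré and Lewbel (2002) treat binary outcomes by means of a special regressor.

**Feature 3: We do not assume completeness.** Botosaru, Muris and Sokullu (2022) treat transformation models with endogenous regressors as a nonparametric instrumental variables problem. This requires an invertible transformation and a completeness-type condition. Their model allows contemporaneous endogeneity and unrestricted time variation, so neither set of results contains the other.

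Our balance condition has the form of the quantile restriction of Chernozhukov and Hansen (2005). Uniqueness for such restrictions is usually obtained from completeness or likelihood ratio conditions. We derive it from two classical tools, a rearrangement inequality and the maximum principle for Markov chains. The second is close in spirit to the connected substitutes argument of Berry, Gandhi and Haile (2013). For a single binary regressor, it resembles the fuzzy changes-in-changes argument of de Chaisemartin and D'Haultfœuille (2018).

**Feature 4: Two periods are enough.** Hu and Shum (2012) and Shiu and Hu (2013) identify general dynamic models with unobserved heterogeneity, using injectivity of integral operators and further periods of data. For a nonlinear autoregression we need only $(Y_0,Y_1,Y_2)$, as in the linear model.

## 3 Identification

We drop the index $i$, set $T=2$, and write $V_t=\alpha-U_t$, so that $Y_t=H(X_t,V_t)$. The regressors take values in a Borel set $\mathcal X$ of a Euclidean space. Let $\pi$ be the distribution of $X_1$, and let $\Pi(x,\cdot)$ be the distribution of $X_2$ given $X_1=x$. "Almost every $x$" refers to $\pi$.

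A *structure* consists of $H$ and a distribution of $(\alpha,U_1,U_2,X_1,X_2)$. An object is *identified* if it is the same in all structures that satisfy the stated assumptions and generate the observed distribution of $(X_1,Y_1,X_2,Y_2)$. Tildes mark a second such structure.

**Assumption 1** [Weak monotonicity]. $H$ is measurable, and $H(x,\cdot)$ is non-decreasing and right continuous for each $x$.

Define $g(x,y)=\inf\{v:H(x,v)\ge y\}\in[-\infty,\infty]$, with $\inf\emptyset=\infty$. Then $H(x,v)\ge y$ if and only if $v\ge g(x,y)$.

**Assumption 2** [Predetermined regressors]. (i) $V_1$ and $V_2$ have the same distribution given $X_1$. (ii) Given $(X_1,X_2)$, the support of $V_2$ is $\mathbb R$.

Assumption 2 holds if $U_t\mid\alpha,X_1,\dots,X_t\sim F(\cdot\mid\alpha)$ for $t=1,2$, where $F(\cdot\mid\alpha)$ has support $\mathbb R$. It places no restriction on how $X_2$ depends on $(\alpha,X_1,Y_1)$.

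### 3.1 Identification strategy: regressor-varying binarization

A *rule* is a measurable function $q:\mathcal X\to\mathbb R$. Its *hurdle* is the unknown function $a(x)=g(x,q(x))$, and
$$D_t\equiv1\{Y_t\ge q(X_t)\}=1\{V_t\ge a(X_t)\}.$$
For any measurable $a:\mathcal X\to[-\infty,\infty]$, define the *imbalance*
$$\Delta_a(X_1)=P\big(a(X_2)\le V_2<a(X_1)\mid X_1\big)-P\big(a(X_1)\le V_2<a(X_2)\mid X_1\big).\tag{3.1}$$

**Lemma 1.** *Under Assumptions 1 and 2(i), $E[D_2-D_1\mid X_1]=\Delta_a(X_1)$.*

*Proof.* By Assumption 2(i), $E[D_1\mid X_1]=P(V_2\ge a(X_1)\mid X_1)$. Subtract this from $P(V_2\ge a(X_2)\mid X_1)$. ∎

A rule with a constant hurdle is therefore balanced. The difficulty is the converse, because the two terms in (3.1) might cancel.

To see why they cannot, suppose that $\mathcal X$ is finite and that $x^*$ maximizes $a$. A unit that starts at $x^*$ cannot face a higher hurdle in period 2, so the second term vanishes at $x^*$. Balance forces the first term to vanish too. Since $V_2$ has full support, every value that can be reached from $x^*$ also maximizes $a$. The same holds for minimizers. If some value can be reached from all others, it is both a maximizer and a minimizer, so $a$ is constant.

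The next two subsections reach this conclusion for general regressors.

### 3.2 Stationary regressors

**Assumption 3** [Stationarity]. (i) $(X_1,V_1)$ and $(X_2,V_2)$ have the same distribution. (ii) If $1\{X_1\in S\}=1\{X_2\in S\}$ almost surely, then $\pi(S)\in\{0,1\}$.

When $H$ is strictly increasing, part (i) says only that the observed pairs $(X_1,Y_1)$ and $(X_2,Y_2)$ have the same distribution. Part (ii) says that the support does not split into two pieces between which nobody moves. It holds, for example, if $\pi\ll\Pi(x,\cdot)$ for almost every $x$. The regressors may be unbounded, and some units may never move.

**Lemma 2.** *Let Assumptions 2 and 3(i) hold. If $\Delta_a=0$ almost surely, then $a(X_1)=a(X_2)$ almost surely.*

*Proof.* The proof is a rearrangement argument. See Appendix A.1. ∎

### 3.3 Arbitrary initial conditions

We now drop stationarity.

**Assumption 4** [Uniform recurrence].

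(i) The distribution of $X_2$ is absolutely continuous with respect to $\pi$. There are $k\ge1$, $\varepsilon\in(0,1]$ and a probability measure $\nu$ such that $k^{-1}\sum_{j=1}^k\Pi^j(x,\cdot)\ge\varepsilon\nu(\cdot)$ for almost every $x$.

(ii) $U_2$ is independent of $(\alpha,X_1,X_2)$ and has a bounded, continuous, positive density $f$.

(iii) $P(|\alpha|>M\mid X_1)\le\bar P(M)$ almost surely, where $\bar P(M)\to0$ as $M\to\infty$.

Part (i) is Doeblin's condition on an observed kernel. The iterates $\Pi^j$ are only a mathematical device, and $X_t$ need not be Markov. Suppose that $\mathcal X$ is the finite support of $\pi$. Then part (iii) is automatic, and part (i) says that some value can be reached from all others.

We call $(k,\varepsilon,f,\bar P)$ the *constants* of Assumption 4. Let $\Lambda:[-\infty,\infty]\to[0,1]$ be the logistic function, which we use only to compactify the line.

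**Lemma 3.** *Let Assumption 4 hold. For each $\eta\in(0,\varepsilon/4)$ there is $\tau>0$, depending only on $\eta$ and the constants, such that $|\Delta_a|\le\tau$ almost surely implies*
$$\operatorname{ess\,sup}\Lambda(a)-\operatorname{ess\,inf}\Lambda(a)\le2\eta .$$

*Proof.* The proof is a quantitative maximum principle, which does not need the maximum to be attained. See Appendix A.2. ∎

### 3.4 The structural function

**Theorem 1.** *Let Assumptions 1 and 2 hold, together with Assumption 3 or Assumption 4. A rule is balanced if and only if its hurdle is constant almost everywhere.*

*Proof.* The result combines Lemmas 1–3. See Appendix A.3. ∎

Any increasing relabelling of $V_t$ can be absorbed into $H$. The next result says that this is the only ambiguity.

**Theorem 2.** *Let Assumptions 1 and 2 hold, and let $H(x,\cdot)$ be continuous and strictly increasing for each $x$.*

*(i) Under Assumption 3 or Assumption 4, $H$ is identified up to relabelling. That is, there is an increasing bijection $\lambda$ of $\mathbb R$ such that $\tilde H(x,v)=H(x,\lambda(v))$ for almost every $x$ and all $v$. For almost every $x$, the counterfactual outcome $H(x,V_t)$ is thus an identified function of $(X_t,Y_t)$.*

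*(ii) Given Assumption 3(i), Assumption 3(ii) is necessary for this conclusion.*

*Proof.* The functions $H(\cdot,v)$ are recovered as balanced rules. See Appendix A.3. ∎

The average and quantile structural functions are identified as a consequence. Taking $X_t=Y_{t-1}$ identifies the nonlinear autoregression $Y_t=H(Y_{t-1},\alpha-U_t)$ from three consecutive observations.

*Remark 1.* Under Assumption 3, the outcome may be transformed differently in each period. Let $Y_t=\phi_t(H(X_t,V_t))$, with $\phi_1$ normalized to the identity and $\phi_2$ unknown and strictly increasing. Let $F_t$ be the distribution function of $Y_t$. Assumption 3(i) gives $F_2\circ\phi_2=F_1$, so $H(X_2,V_2)=F_1^{-1}(F_2(Y_2))$ almost surely. Theorems 1–3 then apply to the transformed data. We make no such claim under Assumption 4.

*Remark 2.* Recurrence cannot be dropped, even with a known transformation and known errors. Let $\alpha,U_1,U_2,X_1$ be independent standard normal variables, and let
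$$Y_t=\alpha-U_t,\qquad X_2=X_1+\alpha+U_1 .$$
The slope is zero. The same data satisfy $Y_t=X_t+\tilde\alpha-\tilde U_t$, with $\tilde\alpha=-X_1-U_1$, $\tilde U_1=-\alpha$ and $\tilde U_2=U_2$. In both structures, the errors are standard normal and independent of the fixed effect, past errors, and current and past regressors.

## 4 Transformation models

We turn to (1.2), where the index structure lets us handle outcomes that are not continuous.

### 4.1 Continuous and censored outcomes

**Assumption 5** [Index].

(i) $H(x,v)=h(m(x)+v)$. For some unknown $c\in[-\infty,\infty)$, $h$ is constant on $(-\infty,c)$, and is continuous and strictly increasing on $(c,\infty)$.

(ii) If $c>-\infty$, then $m$ is bounded below.

(iii) The support of $m(X_1)$ contains an interval of positive length.

The case $c=-\infty$ is that of no censoring. Part (ii) ensures that sufficiently high thresholds avoid the censored region for every $x$. It holds in a dynamic Tobit model whose index is a positive multiple of the lagged outcome.

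**Theorem 3.** *Let Assumptions 1, 2 and 5 hold, together with Assumption 3 or Assumption 4. Then $h$ and $m$ are identified up to location and scale. That is, there are constants $c_1>0$, $c_2$ and $c_3$ such that $\tilde h(c_1v+c_2)=h(v)$ for all $v$, and $\tilde m=c_1m+c_3$ almost everywhere.*

*Proof.* Theorem 1 yields a functional equation whose solutions are affine. See Appendix A.4. ∎

In particular, if $m(x)=x'\beta$ and $\pi$ is not concentrated on a hyperplane, then $\beta/\|\beta\|$ is identified.

### 4.2 Time effects

Let $Z=(Z_1,Z_2)$ be observed, strictly exogenous regressors, write $\Delta Z=Z_2-Z_1$, and consider
$$Y_t=h\big(\delta_t+Z_t'\gamma+m(X_t)+V_t\big),\qquad \delta_1=0,\quad\delta_2=\delta. \tag{4.1}$$

**Assumption 6** [Exogenous regressors].

(i) Assumptions 2 and 4 hold given $Z=z$ for almost every $z$, with constants that do not depend on $z$. The distribution of $X_1$ given $Z=z$ has the same null sets as $\pi$.

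(ii) $m$ and $Z$ are bounded, and $\operatorname{Var}(\Delta Z)$ is nonsingular.

(iii) Zero belongs to the support of $\delta+\Delta Z'\gamma$.

Part (iii) asks that changes in the exogenous regressors can offset the time effect. The analyst need not know where this happens.

**Theorem 4.** *In model (4.1), let $h$ and $m$ satisfy Assumptions 1 and 5, and let Assumption 6 hold. Then $(h,m,\gamma,\delta)$ is identified up to the normalizations in Theorem 3, with $(\tilde\gamma,\tilde\delta)=c_1(\gamma,\delta)$.*

*Proof.* We apply Lemma 3 along values of $Z$ at which the offset becomes exact. See Appendix A.5. ∎

### 4.3 Discrete outcomes

With discrete outcomes, a rule with a constant finite hurdle need not exist, and point identification can fail. The next result shows that the loss is governed by the coarseness of the outcome.

**Theorem 5.** *Let Assumptions 1, 2 and 4 hold, with $H(x,v)=h(x'\beta+v)$ and $\|\beta\|=1$. Suppose that $\pi$ dominates Lebesgue measure on a ball of radius $r_0$. For each $\eta>0$ there is $p>0$, depending only on $\eta$ and the constants of Assumption 4, with the following property. If, almost surely,*
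$$\sup_y P(Y_t=y\mid X_1,\dots,X_t)\le p,\qquad t=1,2,$$
*then every observationally equivalent structure with $\tilde H(x,v)=\tilde h(x'\tilde\beta+v)$ and $\|\tilde\beta\|=1$ that satisfies Assumptions 1 and 2(i) has $\|\tilde\beta-\beta\|\le\eta/r_0$.*

*Proof.* The second structure supplies a nearly balanced rule, to which Lemma 3 applies. See Appendix A.6. ∎

## 5 Estimation

We now show that the balance condition supports estimation at the parametric rate from an i.i.d. sample of size $n$. Let $\mathcal X=\{1,\dots,K\}\times[0,1]^d$ with $d\ge0$, and let $dx$ be the product of counting and Lebesgue measure. Fix an integer $r>d$. Let $\|\cdot\|_{C^r}$ be the largest sup norm of the derivatives of order at most $r$, and let $\Xi$ be its unit ball.

Choose $\theta\in(0,1)$, a compact interval $J$ and a bound $\bar M$. Let $\mathcal Q$ be the set of rules $q:\mathcal X\to J$ with $\|q\|_{C^r}\le\bar M$ whose derivatives of order $r$ are $\bar M$-Lipschitz. The target is the quantile structural function $q_0=H(\cdot,v_0)$, where $P(V_1\ge v_0)=\theta$.

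**Assumption 7** [Smoothness].

(i) $q_0$ belongs to $\mathcal Q$ and takes values in the interior of $J$. For $v$ near $v_0$, $\partial_vH(x,v)$ exists, is positive, and is continuous in $(x,v)$.

(ii) For $y\in J$, the distributions of $(X_1,Y_1)$ and $(X_1,X_2,Y_2)$ have positive $C^r$ densities $p_1(x,y)$ and $p_2(x,x',y)$.

Nothing is assumed about outcomes outside $J$, so censoring is allowed. Write $D_{it}(q)=1\{Y_{it}\ge q(X_{it})\}$ and define
$$S_n(q)=\sup_{\xi\in\Xi}\Big|\frac1n\sum_i\xi(X_{i1})\{D_{i2}(q)-D_{i1}(q)\}\Big|+\Big|\frac1n\sum_iD_{i1}(q)-\theta\Big|.$$
Let $\hat q\in\mathcal Q$ minimize $S_n$ up to an error of $1/n$.

**Theorem 6.** *Under the assumptions of Theorem 1 and Assumption 7,*
$$\sup_{\ell\in\Xi}\Big|\int\ell\,(\hat q-q_0)\,dx\Big|=O_p(n^{-1/2}).$$
*Suppose also that $K=1$, $d\ge1$, and $H(x,v)=h(x'\beta+v)$ with $\|\beta\|=1$. Let $w\ge0$ be a nonzero smooth function with compact support in $(0,1)^d$, and let $\hat b=-\int\hat q\,\nabla w\,dx$. Then $\hat b/\|\hat b\|=\beta+O_p(n^{-1/2})$.*

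*Proof.* The linearized balance condition is the Poisson equation of a Markov kernel, and so is well posed. The use of a weak norm and an adjoint equation follows Ai and Chen (2003). See Appendix A.7. ∎

When $d=0$, the theorem gives the rate $n^{-1/2}$ for $q_0$ itself. We do not study limit distributions, efficiency or computation.

## A Proofs

### A.1 Proof of Lemma 2

Write $A_t=a(X_t)$ and fix $s\in\mathbb R$. Let
$$\chi_t=1\{V_t\ge A_t\}-1\{V_t\ge s\}=1\{A_t\le V_t<s\}-1\{s\le V_t<A_t\}.$$
Assumption 2(i) and $\Delta_a=0$ give $E[\chi_1\mid X_1]=E[\chi_2\mid X_1]$. Multiplying by $1\{A_1\le s\}$ and taking expectations,
$$P(A_1\le V_1<s)=P(A_1\le s,\ A_2\le V_2<s)-P(A_1\le s\le V_2<A_2).$$
By Assumption 3(i), the left side equals $P(A_2\le V_2<s)$. Hence
$$P(A_1>s,\ A_2\le V_2<s)+P(A_1\le s\le V_2<A_2)=0.$$
Both terms must vanish. Given $(X_1,X_2)$, every nonempty open interval has positive probability for $V_2$. Therefore
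$$P(A_2<s<A_1)=P(A_1<s<A_2)=0.$$
This holds for all rational $s$, so $A_1=A_2$ almost surely. ∎

### A.2 Proof of Lemma 3

Let $B=\Lambda(V_2)$ and $b=\Lambda\circ a$. Let $b^+$ and $b^-$ be the essential supremum and infimum of $b$.

*Step 1: two bounds.* There are functions $\omega$ and $\kappa>0$ on $(0,1)$, depending only on the constants, with $\omega(\zeta)\to0$ as $\zeta\to0$. They satisfy, for all intervals $I\subset[0,1]$ and measurable sets $S$,
$$P(B\in I\mid X_1)\le\omega(\zeta)\qquad\text{if }|I|\le\zeta, \tag{A.1}$$
$$P(X_2\in S,\ B\in I\mid X_1)\ge\kappa(\zeta)\{\Pi(X_1,S)-\zeta\}\qquad\text{if }|I|\ge\zeta. \tag{A.2}$$

For (A.1), note that $V_2$ has a conditional density bounded by $\sup f$, and that
$$P(|V_2|>2M\mid X_1)\le\bar P(M)+P(|U_2|>M).$$
The part of $\Lambda^{-1}(I)$ inside $[-2M,2M]$ has length at most $\zeta/\Lambda'(2M)$. Let $\zeta\to0$ and then $M\to\infty$.

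For (A.2), choose $M$ with $\bar P(M)\le\zeta$. The middle third of $I$ lies in $[\zeta/3,1-\zeta/3]$. Its preimage under $\Lambda$ therefore lies in a fixed compact set, and has length at least $4\zeta/3$. Since $f$ is positive and continuous, there is $\kappa(\zeta)>0$ such that $P(B\in I\mid\alpha,X_1,X_2)\ge\kappa(\zeta)$ whenever $|\alpha|\le M$. Integrating over the event $\{X_2\in S,\ |\alpha|\le M\}$ gives (A.2).

*Step 2: one transition.* Let $e=b^+-b$. Absolute continuity gives $e(X_2)\ge0$ almost surely. For $\zeta\in(0,1)$, choose $\zeta'\in(0,\zeta/2]$ and $\tau(\zeta)>0$ such that
$$\tau(\zeta)+\omega(\zeta')\le\kappa(\zeta/2)\,\zeta/2 .$$
We claim that $|\Delta_a|\le\tau(\zeta)$ implies
$$\Pi(x,\{e>\zeta\})\le\zeta\qquad\text{for almost every }x\text{ with }e(x)\le\zeta'. \tag{A.3}$$

If $b^+\le\zeta$, the set $\{e>\zeta\}$ is empty. Otherwise, let $I=[b^+-\zeta,\ b^+-\zeta/2)$ and suppose that $e(X_1)\le\zeta'$.

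The event $\{e(X_2)>\zeta,\ B\in I\}$ implies $b(X_2)\le B<b(X_1)$. By (A.2), the first term of (3.1) is thus at least
$$\kappa(\zeta/2)\{\Pi(X_1,\{e>\zeta\})-\zeta/2\}.$$
The event in the second term of (3.1) implies $B\in[b^+-\zeta',b^+]$. By (A.1), that term is at most $\omega(\zeta')$. The difference of the two terms is at most $\tau(\zeta)$, which gives (A.3).

*Step 3: iteration.* Set $\eta_k=\eta$ and $\eta_{j-1}=\eta_j'$ for $j=k,\dots,1$. Let $\tau=\min_{1\le j\le k}\tau(\eta_j)$.

If $\pi(N)=0$, then absolute continuity and induction give $\Pi^j(x,N)=0$ for all $j$ and almost every $x$. The exceptional sets in (A.3) can therefore be ignored when the kernel is iterated. By induction on $j$, for almost every $x$ with $e(x)\le\eta_0$,
$$\Pi^j(x,\{e>\eta\})\le\Pi^j(x,\{e>\eta_j\})\le\eta_1+\dots+\eta_j\le2\eta,\qquad j=1,\dots,k.$$
Such $x$ form a set of positive measure, by the definition of $b^+$. Assumption 4(i) then yields
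$$\nu(b<b^+-\eta)\le2\eta/\varepsilon<1/2.$$

Now repeat Steps 2 and 3 with $e=b-b^-$ and $I=[b^-+\zeta/2,\ b^-+\zeta]$, exchanging the roles of the two terms in (3.1). This yields $\nu(b>b^-+\eta)<1/2$. Some $x$ therefore satisfies $b^+-\eta\le b(x)\le b^-+\eta$, which proves the lemma. ∎

### A.3 Proof of Theorems 1 and 2

*Theorem 1.* Under either assumption, the distribution of $X_2$ is absolutely continuous with respect to $\pi$. If $a$ is constant almost everywhere, then $a(X_1)=a(X_2)$ almost surely, and the rule is balanced by Lemma 1.

Conversely, balance gives $\Delta_a=0$. Under Assumption 4, apply Lemma 3 and let $\eta\to0$. Under Assumption 3, Lemma 2 shows that each set $\{a\le s\}$ satisfies the premise of Assumption 3(ii). Each such set has probability zero or one, so $a$ is constant.

*Theorem 2(i).* By Assumption 2, $V_1$ has support $\mathbb R$ given $X_1$. For almost every $x$, the ranges of $H(x,\cdot)$ and $\tilde H(x,\cdot)$ thus both equal the interior of the support of $Y_1$ given $X_1=x$. So $\lambda_x(v)=g(x,\tilde H(x,v))$ is a continuous increasing bijection of $\mathbb R$.

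For fixed $v$, the rule $\tilde H(\cdot,v)$ has hurdle $v$ in the second structure, and is therefore balanced. Balance depends only on the observed distribution. Theorem 1, applied to the first structure, shows that $\lambda_x(v)$ is constant almost everywhere in $x$. Taking all rational $v$ and using continuity, $\lambda_x=\lambda$ for almost every $x$.

Finally, $H(x,V_t)=H(x,g(X_t,Y_t))$, and the right side is unchanged by relabelling.

*Theorem 2(ii).* Suppose that $1_S(X_1)=1_S(X_2)$ almost surely and $0<\pi(S)<1$. Set
$$\tilde H(x,v)=H(x,v+1_S(x)),\qquad\tilde\alpha=\alpha-1_S(X_1),\qquad\tilde U_t=U_t .$$
Then $\tilde V_t=V_t-1_S(X_t)$, so the data are unchanged, and Assumptions 1, 2 and 3(i) still hold. The relabelling is $v+1$ on $S$ and $v$ off $S$, so no common $\lambda$ exists. ∎

### A.4 Proof of Theorem 3

Both $h((c,\infty))$ and $\tilde h((\tilde c,\infty))$ equal the interior of the support of $Y_1$. Hence $\psi=\tilde h^{-1}\circ h$ is a continuous increasing bijection from $(c,\infty)$ onto $(\tilde c,\infty)$. Let $\mathcal M$ be the support of $m(X_1)$. Set $s_0=c-\inf\mathcal M$ if $c$ is finite, and $s_0=-\infty$ otherwise.

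For $s>s_0$, the rule $q(x)=h(s+m(x))$ has hurdle $s$ almost everywhere, so it is balanced. Its hurdle in the second structure is $\psi(s+m(x))-\tilde m(x)$. By Theorem 1,
$$\psi(s+m(x))-\tilde m(x)\quad\text{does not depend on }x, \tag{A.4}$$
outside a null set. By taking rational $s$ and using continuity, (A.4) holds for all $s>s_0$ on a single set $\mathcal X_0\subset m^{-1}(\mathcal M)$ of probability one.

The set $m(\mathcal X_0)$ is dense in $\mathcal M$. So for all $u,u'\in\mathcal M$, the difference $\psi(s+u)-\psi(s+u')$ does not depend on $s>s_0$. Let $[u_0,u_0+\eta]\subset\mathcal M$ with $\eta>0$. For $t\in[0,\eta]$, the increment $\psi(v+t)-\psi(v)$ is then the same for all $v>s_0+u_0$. This increment is additive and continuous in $t$, and hence linear. It follows that $\psi(v)=c_1v+c_2$ for $v>s_0+u_0$, with $c_1>0$.

Applying (A.4) to any two points of $\mathcal X_0$, with $s$ large, gives $\tilde m=c_1m+c_3$ on $\mathcal X_0$. Now fix $x'\in\mathcal X_0$ with $m(x')\ge u_0$. For all $s>s_0$ and $x\in\mathcal X_0$, (A.4) gives
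$$\psi(s+m(x))=\psi(s+m(x'))+c_1\{m(x)-m(x')\}=c_1(s+m(x))+c_2 .$$
The points $s+m(x)$ cover $(c,\infty)$. So $\tilde h(c_1v+c_2)=h(v)$ for $v>c$, and $\tilde c=c_1c+c_2$. If $c$ is finite, the identity extends to $v=c$ by right continuity. It also holds for $v<c$, where both sides equal the smallest point of the support of $Y_1$. ∎

### A.5 Proof of Theorem 4

Define $\psi$ and $s_0$ as in Appendix A.4. Fix $s>s_0$, and use the rule $q(x)=h(s+m(x))$ in both periods. In the first structure, $D_t=1\{V_t\ge s-\delta_t-Z_t'\gamma\}$. Therefore
$$|E[D_2-D_1\mid X_1,Z]|\le(\sup f)\,|\delta+\Delta Z'\gamma|. \tag{A.5}$$
By Assumption 6(iii), we can choose values $z^j$ along which the right side tends to zero. We choose them so that (A.5) and Assumption 6(i) hold at each $z^j$, in both structures.

Let $a(x)=\psi(s+m(x))-\tilde m(x)$, which is essentially bounded. Set
$$a_j=a-(z_1^j)'\tilde\gamma,\qquad\sigma_j=\tilde\delta+(\Delta z^j)'\tilde\gamma .$$
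In the second structure, given $Z=z^j$,
$$D_1=1\{\tilde V_1\ge a_j(X_1)\},\qquad D_2=1\{\tilde V_2\ge a_j(X_2)-\sigma_j\}.$$

We first show that $\sigma_j\to0$. Suppose that $\sigma_j\ge\sigma>0$ along a subsequence. The event $a(X_1)>\operatorname{ess\,sup}a-\sigma/2$ has positive conditional probability. On it, $a_j(X_2)-\sigma_j\le a_j(X_1)-\sigma/2$, and hence
$$E[D_2-D_1\mid X_1,Z=z^j]\ge P\big(a_j(X_1)-\sigma/2\le\tilde V_2<a_j(X_1)\mid X_1,Z=z^j\big).$$
The $a_j$ are uniformly bounded, so (A.2) with $S=\mathcal X$ bounds the right side away from zero. This contradicts (A.5). The case $\sigma_j\le-\sigma$ is excluded in the same way, using the essential infimum of $a$.

Replacing $\sigma_j$ by zero changes the conditional mean of $D_2$ by at most $(\sup\tilde f)|\sigma_j|$. So the imbalance of $a_j$ in the second structure, given $Z=z^j$, tends to zero uniformly. By Lemma 3, the essential oscillation of $\Lambda\circ a_j$ tends to zero. Since $a_j$ differs from $a$ by a bounded constant, $a$ is constant almost everywhere.

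This is (A.4), and the rest of Appendix A.4 applies. After normalizing location and scale, we may take $\tilde h=h$ and $\tilde m=m$.

Now condition on $Z=z$, take $s$ large, and use the threshold $h(s+\delta_t+z_t'\gamma+m(X_t))$ in period $t$. In the first structure $D_t=1\{V_t\ge s\}$, so $E[D_1\mid Z=z]=E[D_2\mid Z=z]$. In the second,
$$D_t=1\{\tilde V_t\ge s+\delta_t-\tilde\delta_t+z_t'(\gamma-\tilde\gamma)\}.$$
Given $Z=z$, the variables $\tilde V_1$ and $\tilde V_2$ have a common distribution with full support, so the two hurdles must coincide. Thus $\delta-\tilde\delta+\Delta Z'(\gamma-\tilde\gamma)=0$ almost surely. Assumption 6(ii) gives $\tilde\gamma=\gamma$ and $\tilde\delta=\delta$. ∎

### A.6 Proof of Theorem 5

Let $s$ be a median of $\tilde V_1$, and let $q(x)=\tilde h(x'\tilde\beta+s)$. By monotonicity,
$$\{Y_t>q(X_t)\}\subset\{\tilde V_t>s\}\subset\{\tilde V_t\ge s\}\subset\{Y_t\ge q(X_t)\}.$$
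The two outer events differ by an event of probability at most $p$ given $X_1$. Together with Assumption 2(i), this gives
$$|E[D_2-D_1\mid X_1]|\le p,\qquad \tfrac12\le E[D_1]\le\tfrac12+p .$$

In the first structure, the hurdle of $q$ is $a(x)=G(x'\tilde\beta)-x'\beta$, where $G(u)=\inf\{v:h(v)\ge\tilde h(u+s)\}$ is non-decreasing. Let $a^-$ and $a^+$ be its essential bounds. Choose $M_0$, depending only on the constants, with $P(|V_1|\ge M_0)<1/4$.

If $p\le1/4$, the bounds on $E[D_1]$ show that $[a^-,a^+]$ meets $[-M_0,M_0]$. By Lemmas 1 and 3, $\Lambda(a^+)-\Lambda(a^-)$ is arbitrarily small when $p$ is small. So we can choose $p$, depending only on $\eta$ and the constants, such that $a^+-a^-\le\eta$.

For almost all $x_1,x_2$ in the ball, $(x_1-x_2)'\tilde\beta>0$ then implies $(x_1-x_2)'\beta\ge-\eta$. By continuity, this implication holds for all pairs in the closed ball. If $\tilde\beta\ne\beta$, take
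$$x_1-x_2=2r_0\,(\tilde\beta-\beta)/\|\tilde\beta-\beta\| .$$
Its inner products with $\tilde\beta$ and $\beta$ are $r_0\|\tilde\beta-\beta\|$ and $-r_0\|\tilde\beta-\beta\|$. Hence $r_0\|\tilde\beta-\beta\|\le\eta$. ∎

### A.7 Proof of Theorem 6

Let $S(q)$ be the population version of $S_n(q)$. Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ for the inner product and norm of $L^2(dx)$, and set $\|e\|_*=\sup_{\ell\in\Xi}|\langle\ell,e\rangle|$. Below, $C$ is a constant that does not depend on $q$, $\ell$ or $n$. Probabilities are outer probabilities where necessary.

*Step 1: sampling error.* We use two standard facts.

- A ball of $C^r([0,1]^d)$ has sup-norm metric entropy $O(\epsilon^{-d/r})$ (van der Vaart and Wellner, 1996, Theorem 2.7.1). For $d=0$, the entropy is $O(\log(1/\epsilon))$.
- A class with $\int_0^1\sqrt{\log N_{[\,]}(\epsilon,L^2(P))}\,d\epsilon<\infty$ is Donsker (van der Vaart, 1998, Theorem 19.5).

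The densities are bounded on $J$, so a bracket of width $\epsilon$ for $q$ gives a bracket of $L^2(P)$ size $O(\sqrt\epsilon)$ for $D_t(q)$. The class $\{\xi(X_1)D_t(q):\xi\in\Xi,\ q\in\mathcal Q\}$ therefore has bracketing entropy $O(\epsilon^{-2d/r}+\log(1/\epsilon))$. Since $r>d$, it is Donsker, and $\sup_{\mathcal Q}|S_n-S|=O_p(n^{-1/2})$. As $S(q_0)=0$, we obtain $S(\hat q)=O_p(n^{-1/2})$.

*Step 2: consistency.* If $S(q)=0$, then $q$ is balanced, and by Theorem 1 its hurdle is a constant $v$. The function $v\mapsto P(V_1\ge v)$ is strictly decreasing, so $E[D_1(q)]=\theta$ forces $v=v_0$. Continuity of $H(x,\cdot)$ at $v_0$ then gives $q=q_0$.

The set $\mathcal Q$ is compact in $C^r$ by the Arzelà–Ascoli theorem, and $S$ is continuous on it. Therefore $\|\hat q-q_0\|_{C^r}\to0$ in probability.

*Step 3: linearization.* For any rule $q$ with values in $J$, we have $E[\xi(X_1)\{D_2(q)-D_1(q)\}]=\langle\xi,\Psi(q)\rangle$, where
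$$\Psi(q)(x)=\int_{q_0(x)}^{q(x)}p_1(x,y)\,dy-\iint_{q_0(x')}^{q(x')}p_2(x,x',y)\,dy\,dx'.$$
Let $\bar p_1(x)=p_1(x,q_0(x))$ and $\bar p_2(x,x')=p_2(x,x',q_0(x'))$. Both are positive and $C^r$. Define
$$Le(x)=\bar p_1(x)e(x)-\int\bar p_2(x,x')e(x')\,dx'.$$
The densities are Lipschitz in $y$. With $e=q-q_0$, it follows that
$$\|\Psi(q)-Le\|_{L^1}+\big|E[D_1(q)]-\theta+\langle\bar p_1,e\rangle\big|\le C\|e\|_2^2. \tag{A.6}$$
The rules $H(\cdot,v)$ are balanced for $v$ near $v_0$. Differentiating $\Psi(H(\cdot,v))=0$ at $v_0$ gives $Le_0=0$, where $e_0=\partial_vH(\cdot,v_0)$ is positive and continuous.

*Step 4: the adjoint equation.* Let $L^*$ be the adjoint of $L$. We show that each $\ell\in\Xi$ can be written as
$$\ell=L^*\xi+\mu\bar p_1,\qquad\|\xi\|_{C^r}+|\mu|\le C. \tag{A.7}$$
Set $\mu=\langle\ell,e_0\rangle/\langle\bar p_1,e_0\rangle$ and $\rho=(\ell-\mu\bar p_1)e_0$, so that $\int\rho\,dx=0$. Since $Le_0=0$, the function
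$$R(x,x')=\frac{\bar p_2(x,x')\,e_0(x')}{\bar p_1(x)\,e_0(x)}$$
is a Markov transition density. It is bounded below by a positive constant. The map $\rho\mapsto\rho R=\int\rho(x)R(x,\cdot)\,dx$ is thus a strict $L^1$ contraction on functions with integral zero.

The series $\varphi=\sum_{j\ge0}\rho R^j$ therefore converges, with $\varphi-\varphi R=\rho$ and $\|\varphi\|_{L^1}\le C$. Let $\xi=\varphi/(\bar p_1e_0)$. Then $e_0L^*\xi=\varphi-\varphi R=\rho$, which is the equation in (A.7). Rearranging it,
$$\xi(x')=\frac{\ell(x')-\mu\bar p_1(x')+\int\xi(x)\bar p_2(x,x')\,dx}{\bar p_1(x')} .$$
Since $\|\xi\|_{L^1}\le C$, this expression gives $\|\xi\|_{C^r}\le C$.

*Step 5: the rate.* By (A.7), $\langle\ell,e\rangle=\langle\xi,Le\rangle+\mu\langle\bar p_1,e\rangle$. Combining this with (A.6),
$$\|e\|_*\le C\,S(q)+C\|e\|_2^2\le C\,S(q)+C\|e\|_{C^r}\|e\|_* .$$
Take $q=\hat q$. By Step 2, $C\|e\|_{C^r}\le1/2$ with probability tending to one. Step 1 then gives $\|\hat q-q_0\|_*=O_p(n^{-1/2})$.

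Finally, in the index model, integration by parts gives
$$-\int q_0\nabla w\,dx=\beta\int h'(x'\beta+v_0)\,w(x)\,dx,$$
which is a positive multiple of $\beta$. Each component of $\nabla w$ is a multiple of an element of $\Xi$. So $\hat b$ estimates this vector at rate $n^{-1/2}$, and normalizing it proves the last claim. ∎
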